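\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\OO{\mathcal{O}}
\newcommand\EE{\mathcal{E}}
\newcommand\pp{\mathfrak{p}}
\newcommand\PP{\mathfrak{P}}
\newcommand\mm{\mathfrak{m}}
\newcommand\Nm{\mathrm{N}}
\newcommand\ord{\mathrm{ord}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Wieferich exponents are usually bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $w_p(a)$ be the exponent of $p$ in $a^{p-1}-1$. This number governs the growth of the multiplicative order of $a$ modulo powers of $p$. It was recently shown that $w_p(2)=1$ for a positive proportion of primes, and that for a general base the mean of $w_p(a)$ over $p\le x$ is $O(\sqrt{x})$. We prove unconditionally that, for \emph{every} base, $w_p(a)$ is bounded outside a set of primes of arbitrarily small upper density. In particular, at least $99\%$ of primes satisfy $w_p(a)\le C\log a$, with $C$ absolute. We prove the corresponding boundedness for algebraic numbers, and for points on elliptic curves with complex multiplication.
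\end{abstract}

\maketitle

\section{Introduction}
Let $\alpha\in\Q^\times\setminus\{\pm1\}$, and let $p$ be a prime at which $\alpha$ is a unit. We call $w_p(\alpha)=v_p(\alpha^{p-1}-1)$ the \textsf{Wieferich exponent} of $\alpha$ at $p$. When $p$ is odd, the multiplicative order of $\alpha$ modulo $p^k$ is
\begin{equation}\label{eq:order}
\ord_{p^k}(\alpha)=\ord_p(\alpha)\cdot p^{\max\{0,\,k-w_p(\alpha)\}}.
\end{equation}
So there are two things to understand about orders modulo prime powers, namely $\ord_p(\alpha)$ and $w_p(\alpha)$.

Both appear in the work of Konyagin and Pollack \cite{KP}. Following Just and Pollack \cite{JP}, they ask when $\ord_p(\alpha)>\ord_p(\beta)$ for infinitely many $p$. Their criterion asks for a prime $q$ at which $\beta$ is an even power of $\alpha$ modulo $q^{w_q(\alpha)}$, and part of their sieve argument is spent keeping $w_q(\alpha)$ small. Questions of this type about $\ord_p$ can be answered under GRH, by work of Hooley \cite{Hooley} and J\"arviniemi \cite{Jar}, and proofs of the required hypothesis have now been announced (see \cite{ERH1,ERH2}). We make no use of them. The exponent $w_p$ has not yielded to GRH.

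One expects that $w_p(\alpha)=1$ for almost all $p$. Silverman \cite{Sil88} deduced from the $abc$ conjecture that this happens infinitely often. For $\alpha=2$, Bachmann \cite{Bach} recently gave an unconditional proof, and more than a third of all primes are now known to have $w_p(2)=1$ \cite{third}. There is a similar result for the Fibonacci numbers \cite{WSS}.

Much less is known for a general base. Stewart \cite[Theorem 2]{Stewart} showed that for each integer $a\ge2$ and all large $p$,
\begin{equation}\label{eq:stewart}
w_p(a)<p\exp\Big(-\frac{\log p}{52\log\log p}\Big)\log a .
\end{equation}
The result closest to ours is in the preprint \cite{avg}: for rational $\alpha$ of height $H$, the mean of $w_p(\alpha)$ over $p\le x$ is $O(\sqrt{x}\log H)$. Thus $w_p(\alpha)$ is usually at most about $\sqrt p$. We have not seen it proved, for a general base, that $w_p(\alpha)$ fails to tend to infinity with $p$. Our main result implies that it is usually bounded.

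We work in a number field $K$. Let $\alpha\in K^\times$, not a root of unity. If $p$ is unramified in $K$ and $\alpha$ is a unit at every prime $\pp$ above $p$, put
\[ w_p(\alpha)=\max_{\pp\mid p}\,v_\pp(\alpha^{\Nm\pp-1}-1). \]
For the remaining primes, put $w_p(\alpha)=0$. We write $h(\cdot)$ for the absolute logarithmic Weil height.

\begin{thm}\label{thm:main}
Let $\alpha\in K^\times$, not a root of unity, and let $h=\max\{1,h(\alpha)\}$. For all $x\ge2$ and $V\ge h$,
\[ \sum_{p\le x}\min\{w_p(\alpha),V\}\log p\ \ll_K\ x\sqrt{hV\log(2V/h)}. \]
Consequently, for each $\lambda\ge1$, the primes with $w_p(\alpha)\ge\lambda h$ have upper density $O_K(\sqrt{\log(2\lambda)/\lambda})$.
\end{thm}

Taking $K=\Q$, we obtain an absolute constant $C$ with the following property. For every integer $a\ge2$, the primes with $w_p(a)\le C\log a$ have lower density at least $0.99$. Summing over dyadic values of $V$ shows that $w_p(\alpha)^\theta$ has bounded mean for every $\theta<\frac12$.

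By \eqref{eq:order}, there is also a consequence for the comparison of orders. Given $\alpha,\beta\in\Q^\times\setminus\{\pm1\}$ and $\epsilon>0$, there is a $V$ such that, outside a set of primes of upper density below $\epsilon$,
\[ \ord_{p^k}(\alpha)\ge p^{k-V}\quad\text{and}\quad p^{-V}<\frac{\ord_{p^k}(\alpha)}{\ord_{p^k}(\beta)}<p^{V}\qquad\text{for all }k\ge1. \]

The bound of \cite{avg} corresponds to the single choice $V\asymp hx/\log x$, for which the truncation has no effect (see \eqref{eq:liouville} below). For a fixed integer base one can instead choose $V$ by \eqref{eq:stewart}. This improves the mean to $O(\sqrt x\exp(-\log x/(105\log\log x)))$.

Silverman \cite{Sil88} also considered the analogous problem on elliptic curves, again assuming $abc$. Let $E$ be an elliptic curve over a number field $L$, and let $P\in E(L)$ have infinite order. For a prime $\pp$ of good reduction, let $n_\pp$ be the number of points on the reduced curve. Let $w_\pp(P)$ be the largest $e$ for which $n_\pp P$ reduces to the origin modulo $\pp^e$. At bad primes, put $w_\pp(P)=0$.

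\begin{thm}\label{thm:cm}
Suppose that $E$ has complex multiplication defined over $L$. For $2\le V\le x$,
\[ \sum_{\Nm\pp\le x}\min\{w_\pp(P),V\}\log\Nm\pp\ \ll_{E,L,P}\ x\sqrt{V\log V}. \]
Consequently, the primes of $L$ with $w_\pp(P)\ge V$ have upper density $O_{E,L,P}(\sqrt{\log V/V})$.
\end{thm}

For a CM curve over $\Q$, this applies to the primes that split in the CM field. So every rational point of infinite order on such a curve has bounded Wieferich exponent along a set of primes of positive lower density.

Finally, we record an application to large prime factors. Murata and Pomerance \cite{MP} showed under GRH that $2^n-1$ has a prime factor exceeding $n^{4/3}/\log\log n$ for almost all $n$. In \cite{avg}, the bound $n^{3/2-\epsilon}$ is obtained unconditionally for $a^n-b^n$. Theorem \ref{thm:main} removes the $\epsilon$ from the exponent and covers all Lucas sequences.

\begin{cor}\label{cor:lucas}
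Let $u_n=(\alpha^n-\beta^n)/(\alpha-\beta)$, where $\alpha+\beta$ and $\alpha\beta$ are coprime nonzero integers and $\alpha/\beta$ is not a root of unity. If $\epsilon(n)\to0$, then $u_n$ has a prime factor exceeding $\epsilon(n)n^{3/2}$ for all $n$ outside a set of density zero.
\end{cor}

The proofs use an auxiliary function, and several ingredients are classical. Exploiting a Frobenius relation that survives differentiation is the idea behind Stepanov's method \cite{Step}. Collecting divisibility from many primes at once, and controlling denominators by expanding in an algebraic parameter, go back to the Chudnovskys \cite{CC}. Our zero estimate is a Wronskian argument of Shidlovsky's type (compare \cite{BB}). The deduction of Corollary \ref{cor:lucas} follows the plan of \cite{MP,avg}. We know \cite{avg} only through its stated results, and its method may overlap with ours.

\section{Preliminaries}
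Throughout, $L$ is a number field of degree $d$ with ring of integers $\OO$, and $\OO_\pp$ is the completion at $\pp$. We let $v$ run over the primes of $L$ and the $d$ complex embeddings. We put $\|c\|_\pp=\Nm\pp^{-v_\pp(c)}$, and use the ordinary absolute value at each embedding. Thus for $c\in L^\times$,
\[ \prod_v\|c\|_v=1\qquad\text{and}\qquad\prod_v\max\{1,\|c\|_v\}=e^{d\,h(c)}. \]

We write $y^{[i]}=y^i/i!$. For any ring $R$, the finite sums $\sum r_iy^{[i]}$ with $r_i\in R$ form a ring $R\langle y\rangle$, in which $y^{[i]}y^{[j]}=\binom{i+j}{i}y^{[i+j]}$. Allowing infinite sums gives the ring $R\langle\langle y\rangle\rangle$ of Hurwitz series.

We begin with a version of Siegel's lemma for congruences.

\begin{lem}\label{lem:siegel}
Let $\mm=\prod\pp^{e_\pp}$ be a nonzero ideal of $\OO$. For each $\pp\mid\mm$, let at most $\theta M$ linear forms in $M$ variables be given, with coefficients in $\OO/\pp^{e_\pp}$. Then the forms have a common zero in $\OO^M\setminus\{0\}$ whose entries have absolute value at most $c_L\Nm\mm^{\theta/d}$ in every embedding. Here $c_L\ge1$ depends only on $L$.
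\end{lem}
\begin{proof}
Fix a $\Z$-basis of $\OO$, and let $H=\lfloor\Nm\mm^{\theta/d}\rfloor$. There are $(H+1)^{dM}>\Nm\mm^{\theta M}$ vectors whose coordinates in this basis lie in $[0,H]$. Two of them give the same value to every form, and we take their difference.
\end{proof}

For integers $k\ge0$ and $I\ge1$, define the positive integer $D(k,I)$ by
\[ v_\ell(D(k,I))=\sum_{r\ge1}\min\{I,\lfloor k/\ell^r\rfloor\}\qquad\text{for every prime }\ell. \]

\begin{lem}\label{lem:denom}
Let $D=D(k,I)$, and let $0\le i\le I$.
\begin{enumerate}
\item[(a)] $\log D\le k(\log I+c_0)$, where $c_0\ge1$ is an absolute constant.
\item[(b)] If $p>k/I$, then $v_p(D)=v_p(k!)$.
\item[(c)] For $j\in\Z$, the coefficient of $u^k$ in $D\,(1+u)^j(\log(1+u))^i/i!$ is an integer.
\item[(d)] If $m_1,\dots,m_i$ are positive integers with sum at most $k$, then $m_1\cdots m_i\mid D$.
\end{enumerate}
\end{lem}
\begin{proof}
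The estimates of Chebyshev and Mertens give
\[ \log D\le I\sum_{m\le k/I}\Lambda(m)+k\sum_{k/I<m\le k}\frac{\Lambda(m)}{m}\le k(\log I+O(1)), \]
which is (a). Part (b) is Legendre's formula.

For (c), note that the coefficient of $u^k$ in $(1+u)^j(\log(1+u))^i/i!$ is the coefficient of $s^i$ in $\binom{j+s}{k}$. This is $1/k!$ times a sum of products, each formed by omitting $i$ of the $k$ consecutive integers $j-k+1,\dots,j$. At least $\max\{0,\lfloor k/\ell^r\rfloor-I\}$ of the remaining factors are divisible by $\ell^r$. Summing over $r$ and subtracting $v_\ell(k!)$ leaves $-v_\ell(D)$.

For (d), at most $\min\{I,\lfloor k/\ell^r\rfloor\}$ of the numbers $m_1,\dots,m_i$ are divisible by $\ell^r$.
\end{proof}

Our zero estimate is needed in two settings.
\begin{itemize}
\item \emph{Multiplicative.} Here $\mathcal C=\C^\times$ and $\mathcal A=\C[z]$, with the usual degree. We put $Q\oplus t=Qe^t$ and $\kappa=0$.
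\item \emph{Elliptic.} Here $\mathcal C$ is a complex elliptic curve with its origin removed, and $\mathcal A$ is the ring of regular functions on $\mathcal C$. The degree of a function is the order of its pole at the origin. We put $Q\oplus t=Q+\exp t$ and $\kappa=1$.
\end{itemize}
In both settings, a nonzero $g\in\mathcal A$ has at most $\deg g$ zeros on $\mathcal C$, counted with multiplicity. The derivation $\delta$ given by $(\delta g)(Q)=\frac{d}{dt}g(Q\oplus t)|_{t=0}$ preserves $\mathcal A$ and raises degrees by at most $\kappa$.

\begin{lem}\label{lem:zero}
Let $\mathcal V\subset\mathcal A[y]$ be a complex vector space of dimension $\rho\ge1$ that is stable under $\partial/\partial y$. Suppose that the coefficients of its elements have degree at most $J$. Let $Q_1,\dots,Q_N$ be distinct points of $\mathcal C$. If for each $n$ there is a nonzero $G_n\in\mathcal V$ such that $G_n(Q_n\oplus t,t)$ vanishes to order at least $k$ at $t=0$, then
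\[ N(k-\rho)\le\rho(J+\kappa\rho). \]
\end{lem}
\begin{proof}
Let $B_1,\dots,B_\rho$ be a basis of $\mathcal V$. Put $\nabla=\delta+\partial/\partial y$ and
\[ \mathcal W=\det\big(\nabla^{r-1}B_s\big)_{1\le r,s\le\rho}\in\mathcal A[y]. \]
For each $Q$, the function $\mathcal W(Q\oplus t,t)$ is the Wronskian of the functions $B_s(Q\oplus t,t)$. These are linearly independent. Indeed, $Q\oplus t$ is periodic in $t$, so $G(Q\oplus t,t)$ can vanish identically only if $G=0$. Hence $\mathcal W\ne0$.

The operator $\partial/\partial y$ commutes with $\nabla$ and acts nilpotently on $\mathcal V$, so its trace is zero and $\partial\mathcal W/\partial y=0$. Thus $\mathcal W\in\mathcal A$, and $\deg\mathcal W\le\rho(J+\kappa\rho)$.

A change of basis multiplies $\mathcal W$ by a nonzero constant. Using a basis that contains $G_n$, we see that $\mathcal W$ vanishes to order at least $k-\rho+1$ at $Q_n$. Counting zeros finishes the proof.
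\end{proof}

\section{Proof of Theorem \ref{thm:main}}
The main step is the following proposition.

\begin{prop}\label{prop:main}
Let $\alpha,\gamma\in L^\times$ have height at most $h$, where $h\ge1$, and suppose that neither is a root of unity. Let $X,V,N$ be positive integers with $2\le N\le X$. Let $\mm=\prod\pp^{e_\pp}$ be an ideal such that each $\pp\mid\mm$ lies above a prime $p\le X$ and satisfies
\[ e_\pp\le V,\qquad v_\pp(\alpha)=v_\pp(\gamma)=0,\qquad \alpha^p\equiv\gamma\pmod{\pp^{e_\pp}}. \]
Then
\[ \log\Nm\mm\ \ll_L\ X\Big(Nh+\frac{V\log N}{N}\Big). \]
\end{prop}

Here is the idea. Along the curve $(z,w,y)=(\alpha^ne^t,\gamma^n,t)$, we have
\[ w\equiv z^pe^{-py}\pmod{\pp^{e_\pp}}. \]
Modulo $\pp^{e_\pp}$, the right-hand side is a \emph{polynomial}, of degree at most $X$ in $z$ and less than $V$ in $y$. We can therefore build a single polynomial $A(z,y)+wB(z,y)$, with fairly small coefficients, that is divisible by $\mm$ along all of these curves. On one of the first $N$ curves, it vanishes to order only $O(XV/N)$. The product formula, applied to its leading coefficient there, bounds $\Nm\mm$.

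\subsection{The auxiliary function}
Put $J=4X$ and $I=4V$. We look for
\[ A=\sum_{j<J,\ i<I}a_{ij}z^jy^{[i]},\qquad B=\sum_{j<J,\ i<I}b_{ij}z^jy^{[i]}, \]
with $a_{ij},b_{ij}\in\OO$, such that for every $\pp\mid\mm$,
\begin{equation}\label{eq:cond}
A+z^pe^{-py}B\equiv0\pmod{\pp^{e_\pp}}.
\end{equation}
The congruence refers to the coefficients of the monomials $z^jy^{[i]}$.

In $e^{-py}=\sum_i(-p)^iy^{[i]}$, the terms with $i\ge V$ vanish modulo $\pp^{e_\pp}$. So only monomials with $j<J+X$ and $i<I+V$ matter, and \eqref{eq:cond} amounts to $25XV$ linear congruences in $32XV$ unknowns. By Lemma \ref{lem:siegel}, there is a solution $(A,B)\ne(0,0)$ whose coefficients are bounded in every embedding by
\[ H=c_L\Nm\mm^{25/(32d)}. \]

For $0\le n<N$, let
\[ f_n(t)=A(\alpha^ne^t,t)+\gamma^nB(\alpha^ne^t,t). \]
Substitute $z=\alpha^ne^t$ and $y=t$ in \eqref{eq:cond}. Then $z^pe^{-py}$ becomes $\alpha^{np}$, which is congruent to $\gamma^n$. Hence
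\begin{equation}\label{eq:div}
f_n\in\pp^{e_\pp}\OO_\pp\langle\langle t\rangle\rangle\qquad\text{for all }\pp\mid\mm.
\end{equation}

\subsection{A nonzero coefficient}
The numbers $\gamma^n$ are distinct, so $A+\gamma^nB\ne0$ for at least $N-1\ge N/2$ values of $n$. The points $\alpha^n$ are also distinct. Let $k$ be the least order of vanishing at $t=0$ of any of $f_0,\dots,f_{N-1}$.

Fix an embedding of $L$ in $\C$. Apply Lemma \ref{lem:zero} to the space spanned by $A$, $B$ and all their derivatives in $y$, which has dimension at most $2I$. Since $N\le J/4$, we find that
\begin{equation}\label{eq:k}
k\le2I+\frac{4IJ}{N}\le\frac{5IJ}{N}.
\end{equation}
Choose $n$ with $f_n(t)=ct^k+\cdots$ and $c\ne0$. Put $D=D(k,I)$, and let
\[ M_v=\max\{1,\|\alpha\|_v\}^{NJ}\max\{1,\|\gamma\|_v\}^{N}. \]

\subsection{The product formula}
Since $c$ is the leading coefficient of $f_n$, it is also the coefficient of $u^k$ in $f_n(\log(1+u))$. Lemma \ref{lem:denom}(c) therefore gives
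\begin{equation}\label{eq:finite}
\|Dc\|_v\le M_v\qquad\text{for every finite }v.
\end{equation}

If $\pp\mid\mm$, then $v_\pp(k!\,c)\ge e_\pp$ by \eqref{eq:div}. So by Lemma \ref{lem:denom}(b),
\begin{equation}\label{eq:good}
\|Dc\|_\pp\le\Nm\pp^{-e_\pp}\qquad\text{if }\pp\mid\mm\text{ and }p>k/I.
\end{equation}
The primes $\pp\mid\mm$ not covered by \eqref{eq:good} contribute at most $dV\sum_{p\le k/I}\log p\le dk$ to $\log\Nm\mm$.

In any complex embedding $v$, on the circle $|t|=R$, we have $|f_n(t)|\le2JHM_ve^{JR}$. Cauchy's estimate with $R=k/J$ gives
\begin{equation}\label{eq:arch}
\|c\|_v\le2JHM_v\,(eJ/k)^k.
\end{equation}
(When $k=0$, the last factor is read as $1$, and the terms below that involve $k$ are absent.)

Now apply the product formula to $Dc$. Using \eqref{eq:finite}--\eqref{eq:arch} and Lemma \ref{lem:denom}(a), we obtain
\[ \Big(1-\frac{25}{32}\Big)\log\Nm\mm\le dN(J+1)h+d\log(2c_LJ)+dk\log\frac{C_0IJ}{k}, \]
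where $C_0=e^{c_0+2}$. The last term is an increasing function of $k$ for $k\le C_0IJ/e$, and this range contains the range \eqref{eq:k}. That term is therefore $O(dXV(\log N)/N)$. This proves Proposition \ref{prop:main}.

\subsection{Completion of the proof}
Let $L$ be the Galois closure of $K$, and let $p\le x$ be a prime with $w=w_p(\alpha)\ge1$. Choose a prime $\pp$ of $K$ attaining the maximum in the definition of $w$. Let $\PP$ be a prime of $L$ above $\pp$. It is unramified over $\Q$, and we let $\sigma$ be its Frobenius automorphism.

Since $\Nm\pp-1$ is prime to $p$, there is a root of unity $\omega\in L_\PP$, of order prime to $p$, with $\alpha\equiv\omega\pmod{\PP^w}$. As $\sigma\omega=\omega^p$, it follows that
\[ \alpha^p\equiv\sigma\alpha\pmod{\PP^w}. \]
The two sides are unequal, because $h(\alpha^p)=p\,h(\alpha)>h(\sigma\alpha)$. Hence
\begin{equation}\label{eq:liouville}
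w_p(\alpha)\log p\le d\,h(\alpha^p-\sigma\alpha)\ll_K ph.
\end{equation}

Put $\lambda=V/h$ and $N=\lceil2\sqrt{\lambda\log(2\lambda)}\rceil$, so that $N\ge2$. Suppose first that $N\le x$. For each $\sigma\in\mathrm{Gal}(L/\Q)$, apply Proposition \ref{prop:main} with $\gamma=\sigma\alpha$, with $X=\lfloor x\rfloor$, and with $\lceil V\rceil$ in place of $V$. Take $\mm$ to be the product of $\PP^{\min\{w_p(\alpha),\lceil V\rceil\}}$ over the chosen primes $\PP$ whose Frobenius is $\sigma$. Summing over $\sigma$ gives
\[ \sum_{p\le x}\min\{w_p(\alpha),V\}\log p\ll_K x\Big(Nh+\frac{V\log N}{N}\Big)\ll x\sqrt{hV\log(2\lambda)}. \]
If $N>x$, then by \eqref{eq:liouville} the sum is $O_K(x^2h)=O_K(xNh)$, and the same bound holds.

Finally, each prime $p\in(\sqrt x,x]$ with $w_p(\alpha)\ge V$ contributes at least $\frac12V\log x$ to the sum. This gives the assertion about densities, and Theorem \ref{thm:main} is proved.

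\section{Proof of Theorem \ref{thm:cm}}
The plan is the same as before. The map $z\mapsto z^p$ is replaced by an endomorphism $\pi$ lifting Frobenius, and the relation $w\equiv z^pe^{-py}$ is replaced by $w\equiv\pi z-\exp(\pi y)$. We set this up in \S\ref{sec:frob}, count the resulting congruences in \S\ref{sec:aux}, and finish in \S\S\ref{sec:nonzero}--\ref{sec:prod}. In this section, implied constants may depend on $E$, $L$ and $P$. We may assume that $x$ and $V$ are integers.

Fix a model $\eta^2=\xi^3+a\xi+b$ with $a,b\in\OO$, and let $u=-\xi/\eta$ be the usual parameter at the origin. By \cite[Chapter IV]{AEC}, the series $s=1/\xi$ and $s'=\eta/\xi^2$ lie in $u\OO[[u]]$. Moreover, the formal logarithm and exponential have the form
\begin{equation}\label{eq:formal}
t=\sum_{m\ge1}\frac{c_m}{m}u^m,\qquad u=\sum_{m\ge1}c_m't^{[m]},\qquad c_m,c_m'\in\OO,\quad c_1=c_1'=1.
\end{equation}
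We write $\exp t$ for the point whose parameter is the second series. The ring $\mathrm{End}(E)$ is an imaginary quadratic order. We embed it in $\OO$ through its action on the invariant differential, so that $\nu(\exp t)=\exp(\nu t)$ for $\nu\in\mathrm{End}(E)$.

\subsection{Lifting Frobenius}\label{sec:frob}
Primes $\pp$ of degree greater than one contribute $O(V\sqrt x)$ to our sum, and any fixed finite set of primes contributes $O(V)$. Both amounts are acceptable, since $V\le x$. So we consider only unramified primes $\pp$ of degree one, with $p=\Nm\pp\le x$. We also assume that $p$ is odd, that $p$ does not divide the conductor of $\mathrm{End}(E)$, and that our model has good reduction at $\pp$. Let $\EE$ be the resulting elliptic curve over $\OO_\pp$.

Such a prime $p$ splits in the CM field. By Deuring's theorem \cite[Chapter 13, Theorem 12]{Lang}, reduction modulo $\pp$ is then an isomorphism of endomorphism rings. So some $\pi\in\mathrm{End}(E)$, of degree $p$, reduces to the Frobenius endomorphism. Since Frobenius is inseparable, $\pi\in\pp$.

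The point $(\pi-1)P$ reduces to the origin modulo $\pp$, and $n_\pp(\pi-1)P$ does so modulo $\pp^{w_\pp(P)}$. On the kernel of reduction, multiplication by $n_\pp$ raises $v_\pp(u)$ by exactly $v_p(n_\pp)$. This is at most $1$, because $n_\pp<p^2$. Hence, putting $e_\pp=\min\{w_\pp(P),V\}-1$, we have
\begin{equation}\label{eq:fixed}
\pi Q=Q\ \text{ in }\EE(\OO/\pp^{e_\pp})\qquad\text{for every }Q\in\mathrm{End}(E)\cdot P.
\end{equation}
Let $\mm$ be the product of the $\pp^{e_\pp}$ with $e_\pp\ge1$. Replacing $\min\{w_\pp(P),V\}$ by $e_\pp$ changes our sum by $O(x)$. It therefore suffices to show that $\log\Nm\mm\ll x\sqrt{V\log V}$.

\subsection{The auxiliary function}\label{sec:aux}
Put $J=7x$ and $I=3V$. For $z,w$ on $E$, consider
\[ F(z,w,y)=\sum_{j\le J,\ r\le7,\ i<I}a_{ijr}\,\xi(z)^j\xi(w)^r y^{[i]},\qquad a_{ijr}\in\OO. \]
There are more than $168xV$ unknowns. Let $F^*$ be the associated form of bidegree $(J,7)$ on $\mathbb P^1\times\mathbb P^1$, with coefficients in $\OO\langle y\rangle$.

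Fix $\pp\mid\mm$, and write $e=e_\pp$. Let $R=(\OO/\pp^e)\langle y\rangle$, and let $R_0\subset R$ be the span over $\OO/\pp^e$ of the elements $\pi^iy^{[i]}$, $i\ge0$. Then $R_0$ is a finite local ring whose elements have degree less than $V$ in $y$. By \eqref{eq:formal}, $\tau=\exp(\pi y)$ is a point of $\EE(R_0)$. So we have a morphism
\[ \phi\colon\EE_{R_0}\to(\mathbb P^1\times\mathbb P^1)_{R_0},\qquad z\mapsto\big(\xi(z),\,\xi(\pi z-\tau)\big). \]
The pullback under $\phi$ of the line bundle of bidegree $(J,7)$ has degree $2J+14p$ on the closed fibre. By Riemann--Roch and base change, its global sections form a free $R_0$-module of rank $2J+14p\le28x$.

Choose a basis of this module. Each monomial of bidegree $(J,7)$ pulls back to a vector with entries in $R_0$. Thus $\phi^*F^*$ is a vector of at most $28x$ elements of $R$, each of degree less than $I+V=4V$. The condition
\begin{equation}\label{eq:econd}
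\phi^*F^*=0
\end{equation}
therefore amounts to at most $112xV$ linear congruences modulo $\pp^e$.

By Lemma \ref{lem:siegel}, with $\theta=2/3$, there is a nonzero $F$ satisfying \eqref{eq:econd} for every $\pp\mid\mm$, whose coefficients are bounded in every embedding by $H=c_L\Nm\mm^{2/(3d)}$.

\subsection{A nonzero coefficient}\label{sec:nonzero}
Let $N=28+\lceil\sqrt{V\log V}\rceil$, and note that $N\ll x$. Choose $N$ distinct nonzero endomorphisms $\nu$, each of degree $O(N)$. Since $P$ has infinite order, the points $Q=\nu P$ are distinct and different from the origin. The canonical height of $\nu P$ is $\deg\nu$ times that of $P$, so $h(\xi(Q))\ll N$.

Write $F=\sum_{r\le7}\xi(w)^rA_r(z,y)$. The function $F(\cdot,Q,\cdot)$ vanishes identically for at most $7$ values of $\xi(Q)$, hence for at most $14\le N/2$ of our points. The $A_r$ and their derivatives in $y$ span a space of dimension at most $8I$, whose elements have coefficients of degree at most $2J$. By Lemma \ref{lem:zero}, one of our points $Q=(\xi_0,\eta_0)$ satisfies
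\begin{equation}\label{eq:ek}
F(Q+\exp t,\,Q,\,t)=ct^k+\cdots,\qquad c\ne0,\qquad k\ll V+\frac{V(x+V)}{N}\ll\frac{xV}{N}.
\end{equation}

The addition formula gives $\xi(Q+\exp t)=U/W$, where
\[ U=(\xi_0+as)(1+\xi_0s)+2bs^2-2\eta_0s',\qquad W=(1-\xi_0s)^2, \]
and $s,s'$ are evaluated at $\exp t$. Since $W=1$ at $t=0$, the series
\[ g=W^JF(Q+\exp t,Q,t)=\sum a_{ijr}\,U^jW^{J-j}\xi_0^r\,t^{[i]} \]
also has leading term $ct^k$. Its leading term as a series in $u$ is $cu^k$.

\subsection{The product formula}\label{sec:prod}
Put $M_v=\max\{1,\|\xi_0\|_v\}$ and $D=I!\,D(k,I)$.

Let $v$ be finite. Then $\|\eta_0\|_v\le M_v^{3/2}$, so the coefficients of $U$ and $W$, as series in $u$, have absolute value at most $M_v^2$. By \eqref{eq:formal} and Lemma \ref{lem:denom}(d), for $i<I$ the coefficients of $u^0,\dots,u^k$ in $Dt^{[i]}$ are integral. Hence
\begin{equation}\label{eq:efinite}
\|Dc\|_v\le M_v^{2J+7}.
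\end{equation}

Next let $\pp\mid\mm$ and $e=e_\pp$. Let $S$ be the $\OO_\pp$-span of $t^{[0]},\dots,t^{[k]}$ in $L_\pp[t]/(t^{k+1})$. This is a local ring, and $z=Q+\exp t$ is a point of $\EE(S)$. The substitution $y\mapsto t$ makes $S/\pp^eS$ an $R$-algebra, and by \eqref{eq:fixed},
\[ \pi z-\tau=\pi Q=Q\qquad\text{in }\EE(S/\pp^eS). \]
Let $(U':W')$ be homogeneous coordinates of $\xi(z)$ that generate the unit ideal of $S$. Put $\mu=1$ if $\xi_0\in\OO_\pp$, and $\mu=1/\xi_0$ otherwise. Then $(\mu\xi_0:\mu)$ are coordinates of the same kind for $\xi(Q)$. It follows from \eqref{eq:econd} that
\[ F^*(U',W';\,\mu\xi_0,\mu;\,t)\in\pp^eS. \]
Now $\mu^2U$ and $\mu^2W$ lie in $S$, and $UW'=WU'$. Since $U'$ and $W'$ generate the unit ideal, $(\mu^2U,\mu^2W)$ is an $S$-multiple of $(U',W')$. Therefore $\mu^{2J+7}g\in\pp^eS$, which says that $\mu^{2J+7}k!\,c\in\pp^e\OO_\pp$. By Lemma \ref{lem:denom}(b),
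\begin{equation}\label{eq:egood}
\|Dc\|_\pp\le\Nm\pp^{-e_\pp}M_\pp^{2J+7}\qquad\text{if }\pp\mid\mm\text{ and }p>k/I.
\end{equation}
As before, the other primes $\pp\mid\mm$ contribute $O(k)$ to $\log\Nm\mm$.

In each complex embedding $v$, the functions $s$ and $s'$ are holomorphic and bounded on a closed disc about $t=0$ whose radius depends only on the model of $E$. On this disc, $|U|,|W|\ll M_v^2$. Cauchy's estimate gives
\begin{equation}\label{eq:earch}
\|c\|_v\le HM_v^{2J+7}e^{O(J+k)}.
\end{equation}

We apply the product formula to $Dc$. By \eqref{eq:efinite}--\eqref{eq:earch} and Lemma \ref{lem:denom}(a),
\[ \tfrac13\log\Nm\mm\ll J\,h(\xi_0)+J+k\log I+I\log I. \]
By \eqref{eq:ek} and our choice of $N$, the right-hand side is
\[ \ll xN+\frac{xV\log V}{N}+V\log V\ll x\sqrt{V\log V}. \]
The assertion about densities follows as in \S3, using the prime ideal theorem. Theorem \ref{thm:cm} is proved.

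\section{Proof of Corollary \ref{cor:lucas}}
Assume that $|\alpha|\ge|\beta|$, so that $|\alpha|>1$, and let $\gamma=\alpha/\beta$. Implied constants may now depend on $\alpha$ and $\beta$. Write $\Phi_n=\Phi_n(\alpha,\beta)$ for the value of the homogeneous $n$th cyclotomic polynomial. For $n>2$, this is an integer dividing $u_n$, and $\log|\Phi_n|\ll n$.

We use two facts from \cite[Lemmas 1 and 7]{Stewart}, both valid for large $n$. First, $\log|\Phi_n|\ge\frac12\varphi(n)\log|\alpha|$. Second, every prime factor of $\Phi_n$ is congruent to $\pm1$ modulo $n$, except possibly for one prime dividing $n$, which occurs to the first power.

Fix $\epsilon>0$, let $N$ be large, and put $x=\epsilon N^{3/2}$. Let $\mathcal N$ be the set of $n\in(N,2N]$ for which $u_n$ has no prime factor exceeding $x$.

Suppose that $n\in\mathcal N$, and that $p\equiv\pm1\pmod n$ divides $\Phi_n$. Then $p\ge N$, so $p$ is unramified in $\Q(\alpha)$ and does not divide $n\alpha\beta$. Modulo any prime $\pp$ above $p$, the order of $\gamma$ is exactly $n$. Thus $p$ determines $n$, and
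\[ v_p(\Phi_n)\le v_\pp(\gamma^n-1)\le w_p(\gamma). \]
Also $v_p(\Phi_n)\le\log|\Phi_n|/\log p\le V$, for a suitable $V\asymp N/\log N$. By Theorem \ref{thm:main},
\[ \sum_{n\in\mathcal N}\varphi(n)\ll N\log N+\sum_{p\le x}\min\{w_p(\gamma),V\}\log p\ll N\log N+x\sqrt N\ll\epsilon N^2. \]
Since $\sum_{N<n\le2N}1/\varphi(n)\ll1$, the Cauchy--Schwarz inequality gives $\#\mathcal N\ll\sqrt\epsilon\,N$. As $\epsilon$ is arbitrary, the corollary follows.

\begin{rmk}
Theorem \ref{thm:main} says nothing until $V$ is a large multiple of $h$. In particular, it does not show that $w_p(a)=1$ infinitely often for a general base $a$. In Theorem \ref{thm:cm}, we needed an endomorphism of degree $p$ lifting Frobenius. Our argument therefore leaves open the case of curves without complex multiplication, and the supersingular primes of a CM curve over $\Q$.
\end{rmk}

\end{document}
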